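\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}
\title{A Fox--Milnor condition for the Links--Gould invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Links--Gould polynomial of a knot is a deformation of the square of its Alexander polynomial $\Delta$. We show that the Fox--Milnor condition $\Delta(t)=f(t)f(t^{-1})$ for ribbon knots extends to this deformation: the first order term lies in the ideal generated by $f(t)$ and $f(t^{-1})$. This is an obstruction to being ribbon that does not follow from the Seifert form. The same term attaches a number to each simple root of $\Delta$ on the unit circle. When they are nonzero, these numbers cancel in pairs in a ribbon connected sum, and they give linear lower bounds for the ribbon genus.
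\end{abstract}

\maketitle

\section{Introduction}
The Links--Gould invariant $LG=LG^{2,1}$ is a polynomial in two variables $t_0,t_1$ built from $U_q\gl(2|1)$. It satisfies
$$LG_K(t^{-1},t)=\Delta_K(t)^2,$$
as shown by Kohli \cite{Ko} and extended to all $LG^{n,1}$ by Kohli and Patureau-Mirand \cite{KP}. This raises the question of which theorems on the Alexander polynomial survive the deformation. The genus bound does \cite{KT,LV}. So do the multiplicativity of the top coefficient under Murasugi sum \cite{ALV} and the alternation of signs for alternating links \cite{HK}.

The main four-dimensional property of $\Delta_K$ is the Fox--Milnor condition \cite{FM}. To our knowledge, no counterpart was known for $LG$, or for the other quantum polynomials of a knot. Eisermann's divisibility theorem for the Jones polynomial \cite{Ei} concerns ribbon links with several components. Bar-Natan and van der Veen have proposed to look for a ribbon obstruction among the first quantum corrections to $\Delta_K$ \cite{BV1,BV2}.

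In this paper we find one. Define $\rho_K\in\Z[t^{\pm1}]$ by
$$LG_K(qt^{-1},qt)=\Delta_K(t)^2+2(q-1)\rho_K(t)+O\big((q-1)^2\big).$$
This is the analog for $LG$ of the first correction in Rozansky's expansion of the colored Jones polynomial \cite{Ro}. We prove that if $K$ is ribbon, there are $f,u,v\in\Z[t^{\pm1}]$ such that
$$\Delta_K(t)=f(t)f(t^{-1})\quad\text{and}\quad\rho_K(t)=u(t)f(t)+v(t)f(t^{-1})$$
(Theorem \ref{main}). In particular, every root of $\Delta_K$ on the unit circle is a root of $\rho_K$. There are algebraically slice knots for which this fails.

The method gives more. For a simple root $\xi$ of $\Delta_K$ that is Galois conjugate to $\xi^{-1}$, for instance one on the unit circle, set
$$c_\xi(K)=\frac{\rho_K(\xi)}{\big(\xi\,\Delta_K'(\xi)\big)^2}.$$
Suppose that the numbers $c_\xi(K_1),\dots,c_\xi(K_m)$ are defined and nonzero, and that $K_1\#\cdots\#K_m$ bounds a ribbon surface of genus $g$. Then all but at most $6g$ of them cancel in pairs (Theorem \ref{pairs}). So if $c_\xi(K)\neq0$, the sum of $m$ copies of $K$ has ribbon genus at least $m/6$.

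The closest earlier results are not quantum. Using a theorem of Casson and Gordon \cite{CG}, Miyazaki \cite{Mi} showed that fibered knots with irreducible Alexander polynomials pair off in a ribbon connected sum. Theorem \ref{pairs} pairs numbers rather than knots, but it needs no fibration and it applies in any genus. Park and Powell \cite{PP} obtained a ribbon obstruction from triple linking numbers of curves on a Seifert surface.

Whether all slice knots satisfy our conditions remains open. One that does not would disprove the slice-ribbon conjecture.

\section{The Links--Gould invariant to first order}
We first fix notation for the Burau representation. We then write the $R$-matrix of $LG$ on a product of two exterior algebras, and deduce a formula for $\rho_K$.

\subsection{The Burau representation}
Let $\Lambda=\Z[t^{\pm1}]$, with involution $\bar t=t^{-1}$. Let $E=\Lambda^\ell$, with basis $(e_j)$ and dual basis $(e_j^*)$. For $1\le j<\ell$ set
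$$a_j=te_j-e_{j+1},\qquad\varphi_j=e_j^*-e_{j+1}^*.$$
The Burau representation of the braid group on $\ell$ strands is given by
$$B(\sigma_j)=1-a_j\varphi_j,\qquad B(\sigma_j^{-1})=1-t^{-1}a_j\varphi_j.$$
It fixes the vector $\one=\sum e_j$ and the covector $\uu=\sum t^{j-1}e_j^*$. The $a_j$ form a basis of $\ker\uu$.

For $x\in E$, let $x^\dagger$ be the covector defined by
$$x^\dagger(e_1)=\overline{e_1^*(x)},\qquad x^\dagger(a_j)=\overline{\varphi_j(x)}.$$
The map $x\mapsto x^\dagger$ is a semilinear bijection, with $\one^\dagger=\uu$ and $a_j^\dagger=t^{-1}\varphi_j$. Hence $(B(\sigma_j)x)^\dagger=x^\dagger(1-t^{-1}a_j\varphi_j)$, and for every braid $\gamma$
\begin{equation}\label{unitary}
(B(\gamma)x)^\dagger=x^\dagger B(\gamma)^{-1}.
\end{equation}
This is Squier's unitarity \cite{Sq}.

For $M\in\End(E)$, let $M_\circ$ be the matrix obtained by deleting the first row and column. Suppose that $\beta$ has exponent sum $e$ and closes to a knot $K$. Set
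$$\nu=(\ell-1-e)/2,\qquad D=\det(1-B(\beta)_\circ),$$
so that $\Delta_K=t^\nu D$. We denote by $\Gamma\in\End(E)$ the adjugate matrix $\adj(1-B(\beta)_\circ)$, completed by a zero first row and column.

\subsection{The $R$-matrix}
We recall the definition of $LG$ from \cite{DKL,Ko}. Let $W$ have basis $v_1,\dots,v_4$, and write $v_{ij}=v_i\otimes v_j$. Set $w=t_0t_1$ and $Y^2=(t_0-1)(1-t_1)$. The $R$-matrix $S$ multiplies $v_{11},v_{22},v_{33},v_{44}$ by $t_0,-1,-1,t_1$. On $(v_{1i},v_{i1})$ and $(v_{i4},v_{4i})$ for $i=2,3$, and on $(v_{14},v_{23},v_{32},v_{41})$, it acts respectively by
$$\begin{pmatrix}0&t_0^{1/2}\\t_0^{1/2}&t_0-1\end{pmatrix},\quad
\begin{pmatrix}0&t_1^{1/2}\\t_1^{1/2}&t_1-1\end{pmatrix},\quad
\begin{pmatrix}0&0&0&1\\0&w-1&-w^{1/2}&-w^{1/2}Y\\0&-w^{1/2}&0&Y\\1&-w^{1/2}Y&Y&Y^2\end{pmatrix}.$$
With $\mu=\operatorname{diag}(t_0^{-1},-t_1,-t_0^{-1},t_1)$, the invariant of the closure of $\beta$ is defined by
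$$\tr_{2,\dots,\ell}\big((\Id\otimes\mu^{\otimes\ell-1})S(\beta)\big)=LG\cdot\Id_W.$$
It is symmetric in $t_0,t_1$, multiplicative under connected sum, zero on split links, and unchanged when all orientations are reversed. Taking the mirror image inverts both variables, so it changes the sign of $\rho$.

From now on $t_0=t^{-1}$ and $t_1=wt$. We extend scalars as needed and identify $W^{\otimes\ell}$ with $\ext(E\oplus E)=\ext E\otimes\ext E$. Here $v_1,v_2,v_3,v_4$ in position $j$ correspond to $1$, $(e_j,0)$, $(0,e_j)$ and $(e_j,0)\wedge(0,e_j)$. For subsets $I,J$ of $\{1,\dots,\ell\}$, let $d$ multiply $e_I\otimes e_J$ by
$$\Big(\frac{Y}{t^{1/2}-t^{-1/2}}\Big)^{|I\cap J|}\;t^{-\frac12(\sum_Ii+\sum_Jj)}\;w^{\frac12\#\{(i,j)\in I\times J\,:\,i<j\}}.$$
Set $R(\sigma_j)=t\,dS(\sigma_j)d^{-1}$. This operator involves only the strands $j$ and $j+1$, so we describe it for $\ell=2$.

On $\ext E\otimes1$ and on $1\otimes\ext E$ it is $\ext B(\sigma_1)$. On $E\otimes E$, in the basis $e_1\otimes e_1$, $e_1\otimes e_2$, $e_2\otimes e_1$, $e_2\otimes e_2$, it is
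\begin{equation}\label{L}
\begin{pmatrix}(1-t)(1-wt)&t(1-wt)&t(1-wt)&t^2\\w(1-t)&(w-1)t&wt&0\\1-t&t&0&0\\1&0&0&0\end{pmatrix}.
\end{equation}
On $\ext^2E\otimes E$, $E\otimes\ext^2E$ and $\ext^2E\otimes\ext^2E$ it is
\begin{equation}\label{blocks}
-t\begin{pmatrix}1-wt&t\\w&0\end{pmatrix},\qquad-t\begin{pmatrix}1-wt&wt\\1&0\end{pmatrix},\qquad wt^2.
\end{equation}
At $w=1$ we get $R=\ext B\otimes\ext B$, which is the observation of \cite{Ko}.

For any $\ell$, let $L$ be the restriction of $R$ to $E\otimes E$. It is a form of the Lawrence--Krammer representation, which Ito \cite{It} used in a similar way for the colored Jones polynomial. Write
$$L(\gamma)=B(\gamma)\otimes B(\gamma)+(w-1)\dot L(\gamma)+O\big((w-1)^2\big).$$
Differentiating \eqref{L} gives a matrix of rank one:
\begin{equation}\label{Ldot}
\dot L(\sigma_j)=-(e_j\otimes a_j)\big((1-t)e_j^*\otimes e_j^*+t\,e_j^*\otimes e_{j+1}^*+t\,e_{j+1}^*\otimes e_j^*\big).
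\end{equation}

\subsection{A formula for $\rho_K$}
For $M\in\End(E)$, let $M^\wedge$ be the derivation of $\ext E$ that extends $M$. For $Z=\sum M_i\otimes N_i$, set $\widehat Z=\sum M_i^\wedge\otimes N_i^\wedge$.

\begin{lemma}\label{twobody}
For every braid $\gamma$ there is $Z\in\End(E)\otimes\End(E)$ such that, modulo $(w-1)^2$,
$$R(\gamma)=\big(1+(w-1)\widehat Z\big)\big(\ext B(\gamma)\otimes\ext B(\gamma)\big).$$
Moreover $\dot L(\gamma)=Z\big(B(\gamma)\otimes B(\gamma)\big)$.
\end{lemma}
\begin{proof}
The map $Z\mapsto\widehat Z$ is linear and commutes with conjugation by $B\otimes B$. So operators of this form make a group, and it is enough to treat $\ell=2$, $\gamma=\sigma_1$. Take
$$Z=-e_1e_1^*\otimes a_1e_2^*-e_1e_2^*\otimes a_1\big(e_1^*+(t-1)e_2^*\big).$$
On $E\otimes E$ the claim is \eqref{Ldot}. On $\ext^0E$ a derivation vanishes, and on $\ext^2E$ it acts by its trace. Therefore $\widehat Z$ acts on the three spaces of \eqref{blocks} by
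$$-a_1e_2^*,\qquad e_1(e_1^*-e_2^*),\qquad1.$$
Multiplying on the right by the values of \eqref{blocks} at $w=1$ gives their derivatives in $w$. The last assertion follows by restriction to $E\otimes E$.
\end{proof}

\begin{prop}\label{formula}
If $\beta$ closes to a knot $K$, then
$$\rho_K=t^{2\nu}\Big(\tr\big((\Gamma\otimes\Gamma)\dot L(\beta)\big)-D\,\tr\big(\Gamma B(\beta)\big)\Big)-t\Delta_K\Delta_K'.$$
\end{prop}
\begin{proof}
Let $\operatorname{str}$ be the sum of the diagonal entries indexed by subsets of $\{2,\dots,\ell\}$, each counted with the parity of the degree. Conjugation by $d$ does not change diagonal entries. So evaluating the definition of $LG$ on $v_1$ gives
$$LG_K(t^{-1},wt)=t^{2\nu}\operatorname{str}\big((w^{\Id^\wedge}\otimes1)\,R(\beta)\big).$$
On one exterior algebra we have $\operatorname{str}(\ext M)=\det(1-M_\circ)$. Differentiating at $M=B(\beta)$ gives
$$\operatorname{str}\big(N^\wedge\ext B(\beta)\big)=-\tr\big(\Gamma NB(\beta)\big).$$
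By Lemma \ref{twobody}, the derivative of $LG_K(t^{-1},wt)$ at $w=1$ is thus the first term of the formula. Finally, $LG_K(qt^{-1},qt)$ is obtained by replacing $(t,w)$ with $(t/q,q^2)$, which produces the last term.
\end{proof}

In particular $\rho_K\in\Lambda$. The matrices involved have size at most $\ell^2$, so $\rho_K$ is computable in polynomial time.

\section{A quartic form at the roots of the Alexander polynomial}
Modulo $\Delta_K$, only the trace involving $\dot L$ survives in Proposition \ref{formula}. We show that it vanishes on bands. We then turn it into a quartic form that depends only on the knot.

\subsection{Bands}
A \emph{band} is a conjugate of some $\sigma_j^{\pm1}$. Let $k$ be a commutative $\Lambda$-algebra. Derivatives in $t$ are always taken before mapping to $k$. We say that a braid $\gamma$ \emph{fixes} $M\in\End(k^\ell)$ if $B(\gamma)M=M=MB(\gamma)$. When $\gamma$ fixes $M$ and $N$, set
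$$H_\gamma(M)=\tr\big(M\,t\partial_tB(\gamma)\big),\qquad Q_\gamma(M,N)=\tr\big((M\otimes N)\dot L(\gamma)\big).$$

\begin{lemma}\label{band}
\begin{enumerate}
\item On the group of braids that fix $M$ and $N$, the maps $\gamma\mapsto H_\gamma(M)$ and $\gamma\mapsto Q_\gamma(M,N)$ are homomorphisms to $(k,+)$.
\item Both numbers are unchanged if $\gamma$ is conjugated by $\delta$ while $M$ and $N$ are conjugated by $B(\delta)$.
\item Both vanish if $\gamma$ is a product of bands, each of which fixes $M$ and $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\mathbb B=B\otimes B$. The Leibniz rule
$$\dot L(\gamma\delta)=\dot L(\gamma)\mathbb B(\delta)+\mathbb B(\gamma)\dot L(\delta)$$
gives (1) for $Q$. With $\gamma'=\delta\gamma\delta^{-1}$ and $T=\dot L(\delta)\mathbb B(\delta)^{-1}$, it also gives
$$\dot L(\gamma')=\mathbb B(\delta)\dot L(\gamma)\mathbb B(\delta)^{-1}+T\,\mathbb B(\gamma')-\mathbb B(\gamma')\,T.$$
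The last two terms cancel in the trace against a matrix fixed by $\gamma'$, which proves (2). The same computations apply to $H$.

By (1) and (2), it is enough to prove (3) for $\gamma=\sigma_j$. If $\sigma_j$ fixes $M$ and $N$, then $\varphi_jM=0$ and $Na_j=0$, since $a_j$ and $\varphi_j$ each have an invertible coordinate. The first equality and $\partial_tB(\sigma_j)=-e_j\varphi_j$ give $H_\gamma(M)=0$. The second and \eqref{Ldot} give $Q_\gamma(M,N)=0$.
\end{proof}

\subsection{The form and its invariance}\label{S:form}
Let $\xi\neq1$ be a nonzero algebraic number that is Galois conjugate to $\xi^{-1}$. Take $k=\Q(\xi)$ with $t=\xi$. The involution of $\Lambda$ extends to $k$, so $\dagger$ is defined on $k^\ell$. For a braid $\beta$ set
$$X_\beta=\ker(1-B(\beta))/k\one.$$
By \eqref{unitary}, $\dagger$ maps the fixed vectors of $B(\beta)$ onto its fixed covectors. For fixed vectors $x,x',y,y'$ we can therefore define
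$$H(x;y)=H_\beta(xy^\dagger),\qquad Q(x,x';y,y')=Q_\beta(xy^\dagger,x'y'^\dagger).$$
These expressions are linear in $x,x'$ and semilinear in $y,y'$.

\begin{lemma}\label{descend}
The forms $H$ and $Q$ are well defined on $X_\beta$.
\end{lemma}
\begin{proof}
Write $B=B(\beta)$. Differentiating $B\one=\one$ and $\uu B=\uu$ gives $(\partial_tB)\one=0$ and $\uu\,\partial_tB=(\partial_t\uu)(1-B)$. This settles the case of $H$.

For $Q$, define $F:E\to E\otimes E$ and $\Pi:E\otimes E\to\ext^2E$ by
\begin{gather*}
F(e_i)=e_i\otimes\Big((1-t)\sum_{j<i}e_j+(1-wt)e_i+w(1-t)\sum_{j>i}e_j\Big),\\
\Pi(e_i\otimes e_j)=e_i\wedge e_j\ \ (i\le j),\qquad\Pi(e_i\otimes e_j)=w\,e_i\wedge e_j\ \ (i>j).
\end{gather*}
The following identities hold for every braid:
\begin{enumerate}
\item[(a)] $L=B\otimes B$ on antisymmetric tensors;
\item[(b)] $\Pi L=(\ext^2B)\Pi$;
\item[(c)] $LF=FB$;
\item[(d)] $(\Id\otimes\uu)\dot L=0$.
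\end{enumerate}
It suffices to check them for $\sigma_j$. When both indices lie in $\{j,j+1\}$, (a)--(c) are read from \eqref{L}. Otherwise $L(\sigma_j)$ acts as $B(\sigma_j)\otimes B(\sigma_j)$, and the identities hold because the coefficients of $F$ and $\Pi$ depend only on the order of the indices. Identity (d) follows from \eqref{Ldot} and $\uu(a_j)=0$.

Now differentiate (a)--(c) at $w=1$, and evaluate between fixed vectors and fixed covectors. The terms containing the derivative of $\Pi$ or of $F$ cancel. So (a) and (b) say that $Q$ is symmetric in $x,x'$ and in $y,y'$. Identity (c) says that $(1-\xi)Q(x,\one;y,y')=0$, and (d) says that $Q(x,x';y,\one)=0$.
\end{proof}

\begin{prop}\label{invariance}
Up to isomorphism, the triple $(X_\beta,H,Q)$ depends only on the knot $K$ obtained by closing $\beta$. We denote it by $(X_K,H,Q)$. The triple of a connected sum is the orthogonal direct sum of the triples of the summands.
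\end{prop}
\begin{proof}
Invariance under conjugation follows from Lemma \ref{band}(2) and \eqref{unitary}.

Let $\beta=\beta_1\beta_2$, where $\beta_1$ uses the strands $1,\dots,p$ and $\beta_2$ uses the strands $p,\dots,\ell$. If $B(\beta)x=x$, then
$$B(\beta_2)x-x=B(\beta_1)^{-1}x-x.$$
This vector is a multiple of $e_p$ and lies in $\ker\uu$, so it is zero. Hence $x$ is fixed by both $\beta_1$ and $\beta_2$. Restriction to the two sets of strands gives an isomorphism $X_\beta\cong X_{\beta_1}\oplus X_{\beta_2}$.

By Lemma \ref{band}(1), each form of $\beta$ is the sum of a term for $\beta_1$ and a term for $\beta_2$. The matrices $\partial_tB(\beta_i)$ and $\dot L(\beta_i)$ involve only the strands of $\beta_i$. On these strands, the restriction of $y^\dagger$ and the dagger of the restriction of $y$ agree on the $a_j$, so they differ by a multiple of $\uu$. By Lemma \ref{descend}, the term for $\beta_i$ is the form of $X_{\beta_i}$. So the direct sum is orthogonal.

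If $\beta_2=\sigma_p^{\pm1}$ and $\ell=p+1$, then $X_{\beta_2}=0$. This gives invariance under stabilization, and Markov's theorem proves the first claim. In general $\beta$ closes to the connected sum of the closures of $\beta_1$ and $\beta_2$, which proves the second.
\end{proof}

\subsection{Simple roots}
\begin{lemma}\label{simple}
We have $X_\beta\cong\ker(1-B(\beta)_\circ)$, so $X_K=0$ if $\Delta_K(\xi)\neq0$. If $\xi$ is a simple root of $\Delta_K$, then $X_K$ is a line, and any generator $x$ satisfies
$$H(x;x)\neq0\quad\text{and}\quad Q(x,x;x,x)=c_\xi(K)\,H(x;x)^2.$$
\end{lemma}
\begin{proof}
Each class in $X_\beta$ has a unique representative with zero first coordinate. Conversely, extend a vector of $\ker(1-B(\beta)_\circ)$ by a zero first coordinate to get $x$. Then $B(\beta)x-x$ is a multiple of $e_1$ killed by $\uu$, so $x$ is fixed. The same argument applies to covectors, using $\one$ in place of $\uu$.

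At a simple root, $1-B(\beta)_\circ$ has corank one. So $\Gamma=xy^\dagger$, where $x$ and $y$ both represent generators of $X_\beta$. Jacobi's formula for the derivative of $D$ and Proposition \ref{formula} give
$$\xi\Delta_K'(\xi)=-\xi^\nu H(x;y),\qquad\rho_K(\xi)=\xi^{2\nu}Q(x,x;y,y).$$
The ratio $Q(x,x;y,y)/H(x;y)^2$ does not depend on the two generators, and the result follows.
\end{proof}

\section{Ribbon knots and the Fox--Milnor condition}

\subsection{Braided surfaces}\label{S:braided}
Ribbon surfaces are assumed connected and oriented. Rudolph \cite{Ru} proved that a knot bounding a ribbon surface of genus $g$ is the closure of a braid
$$\beta=\beta_1\cdots\beta_n,\qquad n=\ell-1+2g,$$
where the $\beta_i$ are bands on $\ell$ strands.

If $\beta_i=\delta\sigma_j^{\pm1}\delta^{-1}$, set $r_i=B(\delta)a_j$. By \eqref{unitary}, we have $B(\beta_i)=1-\kappa_ir_ir_i^\dagger$, where $\kappa_i$ is $t$ or $1$. Let $A$ be the matrix with columns $r_i$, and let $\Phi$ be the matrix with rows $r_i^\dagger$. Expanding the product gives
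$$1-B(\beta)=AU\Phi,$$
where $U$ is upper triangular with diagonal entries $\kappa_i$. Deleting the first row of $A$ and the first column of $\Phi$, we get matrices $A_\circ$ and $\Phi_\circ$ such that
\begin{equation}\label{factor}
1-B(\beta)_\circ=A_\circ U\Phi_\circ.
\end{equation}

Write $r_i=\sum_jC_{ji}a_j$, so that $r_i^\dagger=t^{-1}\sum_j\overline{C_{ji}}\varphi_j$. With their first coordinates deleted, the $a_j$ form a triangular matrix with diagonal entries $-1$, and so do the $\varphi_j$. Hence $A_\circ$ and $\Phi_\circ$ are the products of $C$ and $\overline C{}^{\,T}$ with invertible matrices.

\subsection{The main theorem}
\begin{theo}\label{main}
If $K$ is a ribbon knot, there is $f\in\Z[t^{\pm1}]$ such that
$$\Delta_K=f\bar f\quad\text{and}\quad\rho_K\in(f,\bar f)\subset\Z[t^{\pm1}].$$
\end{theo}
\begin{proof}
Here $g=0$, so all matrices in \eqref{factor} are square. Set $f=\det C$. Up to units, $\det A_\circ=f$ and $\det\Phi_\circ=\bar f$, so $\Delta_K=f\bar f$. This last equality is exact because both sides are symmetric and positive at $t=1$.

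By \eqref{factor},
$$\adj(1-B(\beta)_\circ)=\adj(\Phi_\circ)\adj(U)\adj(A_\circ).$$
So $\Phi\Gamma$ is divisible by $\bar f$, and $\Gamma A$ is divisible by $f$. Over the ring $k=\Lambda/(f,\bar f)$ we thus have $r_i^\dagger\Gamma=0$ and $\Gamma r_i=0$ for all $i$. This means that every band $\beta_i$ fixes $\Gamma$. By Lemma \ref{band}(3),
$$\tr\big((\Gamma\otimes\Gamma)\dot L(\beta)\big)=0\quad\text{in }k.$$
The other terms in Proposition \ref{formula} are multiples of $\Delta_K$, so $\rho_K=0$ in $k$.
\end{proof}

The following consequence can be tested without knowing $f$.

\begin{cor}\label{roots}
Let $K$ be a ribbon knot. Over $\Q$ or over any $\mathbb F_p$, each irreducible factor of $\Delta_K$ that is symmetric up to a unit divides $\rho_K$. In particular, if $\Delta_K(\xi)=0$ and $|\xi|=1$, then $(\xi^{-1},\xi)$ is a singular point of the curve $LG_K=0$.
\end{cor}
\begin{proof}
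Such a factor divides one of $f,\bar f$, hence both. At $(\xi^{-1},\xi)$, the derivatives of $LG_K(qt^{-1},qt)$ in $t$ and $q$ are $2\Delta_K\Delta_K'$ and $2\rho_K$, and both vanish.
\end{proof}

\subsection{Connected sums and the ribbon genus}
Let $\xi$ and $k=\Q(\xi)$ be as in Section \ref{S:form}.

\begin{prop}\label{metabolic}
If $K$ bounds a ribbon surface of genus $g$, then $H$ and $Q$ vanish identically on a subspace $P\subset X_K$ with $\dim P\ge\frac12\dim X_K-g$.
\end{prop}
\begin{proof}
Use the braid of Section \ref{S:braided} and set $P=\ker\Phi/k\one$. Vectors of $\ker\Phi$ are fixed by every band $\beta_i$, and so are their daggers. By Lemma \ref{band}(3), $H$ and $Q$ vanish on $P$.

Both $A_\circ$ and $\Phi_\circ$ have the rank of $C$, which is $\ell-1-\dim P$. Lemma \ref{simple} and Sylvester's rank inequality applied to \eqref{factor} give
$$\ell-1-\dim X_K\ \ge\ 2(\ell-1-\dim P)-(\ell-1+2g).\qedhere$$
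\end{proof}

We need the linear version of Kneser's theorem \cite{MZ,BL}. Give $k^n$ the coordinatewise product. For a subspace $V$, let $V^2$ be the span of the products of two elements of $V$. The theorem states that if $V\neq0$, and if scalars are the only $z\in k^n$ with $zV^2\subset V^2$, then $\dim V^2\ge2\dim V-1$.

\begin{theo}\label{pairs}
Let $K=K_0\#K_1\#\cdots\#K_m$. Assume that $\Delta_{K_0}(\xi)\neq0$ and that $\xi$ is a simple root of $\Delta_{K_i}$ for $1\le i\le m$. Write $c_i=c_\xi(K_i)$.
\begin{enumerate}
\item If $m=2$ and $K$ is ribbon, then $c_1+c_2=0$.
\item If no $c_i$ is zero and $K$ bounds a ribbon surface of genus $g$, then all but at most $6g$ of the indices $1,\dots,m$ can be arranged in disjoint pairs $\{i,j\}$ with $c_i+c_j=0$.
\end{enumerate}
\end{theo}
\begin{proof}
By Proposition \ref{invariance} and Lemma \ref{simple}, we can identify $X_K$ with $k^m$ so that
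$$H(x;y)=\sum h_ix_i\bar y_i,\qquad Q(x,x';y,y')=\sum c_ih_i^2\,x_ix_i'\,\bar y_i\bar y_i',$$
with all $h_i\neq0$. Let $P$ be given by Proposition \ref{metabolic}, so $\dim P\ge m/2-g$.

Suppose that $x\neq0$ is supported on two indices $i,j$, and that $H(x;x)$ and $Q(x,x;x,x)$ vanish. The numbers $z_i=h_ix_i\bar x_i$ and $z_j=h_jx_j\bar x_j$ then satisfy
$$z_i=-z_j\neq0,\qquad c_iz_i^2+c_jz_j^2=0.$$
Hence $c_i+c_j=0$. This proves (1).

We turn to (2). The space $P^2$ is totally isotropic for the nondegenerate diagonal form $\sum c_ih_i^2x_i\bar y_i$. The set $\{z:zP^2\subset P^2\}$ is a unital subalgebra of $k^m$. It is therefore spanned by the indicator vectors of the blocks of a partition of $\{1,\dots,m\}$.

For a block $I$, let $P_I$ be the projection of $P$ to $k^I$. The space $P_I^2$ is the projection of $P^2$, and it is contained in $P^2$. So it is totally isotropic, and only scalars of $k^I$ stabilize it. If $P_I\neq0$, Kneser's theorem gives
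$$2\dim P_I-1\ \le\ \dim P_I^2\ \le\ |I|/2.$$
Thus each block satisfies either $\dim P_I\le|I|/3$, or $|I|=2$ and $\dim P_I=1$.

Among the blocks of the second kind, let $a$ be the number of those for which $H$ vanishes on $P_I$, and let $b$ be the number of the others. By the argument for (1), each of the $a$ blocks is a pair with $c_i+c_j=0$. The form $H$ has rank at least $b$ on $\bigoplus_IP_I$, and it vanishes on the subspace $P$. So $P$ has codimension at least $b/2$ in this sum, and
$$\frac m2-g\ \le\ \dim P\ \le\ a+\frac b2+\frac{m-2a-2b}3\ \le\ a+\frac{m-2a}3.$$
This gives $m-2a\le6g$.
\end{proof}

Let $-K$ be the reversed mirror image of $K$, so that $c_\xi(-K)=-c_\xi(K)$. If there is a ribbon concordance between $K$ and $K'$, then $K\#-K'$ is ribbon.

\begin{cor}\label{genus}
Let $\xi$ be a simple root of $\Delta_K$ and of $\Delta_{K'}$.
\begin{enumerate}
\item If $K\#-K'$ is ribbon, then $c_\xi(K)=c_\xi(K')$.
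\item If $c_\xi(K)\neq0$, every ribbon surface bounded by the sum of $m$ copies of $K$ has genus at least $m/6$.
\end{enumerate}
\end{cor}

\subsection{Examples}
Let $L_n$ be the link obtained by inserting $n$ positive full twists in two oppositely oriented strands. Let $L_\infty$ be the link obtained by cutting the band that they bound. Ishii's skein relation \cite{Is} reads
$$LG_{L_{n+1}}-(1+t_0t_1)LG_{L_n}+t_0t_1LG_{L_{n-1}}=-2(1-t_0)(1-t_1)LG_{L_\infty}.$$
Define $\rho$ for links by the same expansion as for knots. Let $\nabla$ be the Conway polynomial, with $z^2=t-2+t^{-1}$. Divide the relation by $q$ and use $\nabla_{n+1}-\nabla_n=z\nabla_\infty$. The first order terms give
\begin{equation}\label{skein}
\rho_{n+1}-2\rho_n+\rho_{n-1}=2z\nabla_\infty\nabla_n+2z^2\rho_\infty.
\end{equation}

Let $[n_1,\dots,n_r]$ be the boundary of a linear plumbing of unknotted annuli with $n_i$ full twists, where $[1]$ is the positive Hopf link. Since $LG_{[1]}=(t_0-1)(1-t_1)$ and $[0]$ is split, \eqref{skein} gives $\rho_{[n]}=n(2n^2+1)z^2/6$. The knot $[a,0]$ is trivial and $[a,-a]$ is amphichiral, so $\rho$ vanishes on both. A second use of \eqref{skein} yields
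$$\nabla_{[a,b]}=1+ab\,z^2,\qquad\rho_{[a,b]}=ab(a+b)\Big(z^2+\frac{2ab+1}6z^4\Big).$$

\emph{A ribbon knot.} For the stevedore knot $[1,-2]$ we can take $f=t-2$, and $(f,\bar f)=(3,t+1)$. Here $\rho=2z^2-z^4$ takes the value $-24$ at $t=-1$, in agreement with Theorem \ref{main}. It is not divisible by $f$, and it does not lie in $(f,\bar f)^2$. So the theorem cannot be strengthened in either of these ways.

\emph{An algebraically slice knot.} The knots $J_n=[1,1,n,-1]$ have
$$\nabla=1-nz^2(1+z^2)\quad\text{and}\quad L_\infty=[1,1]\#[-1].$$
At $z^2=-1/2$ we find $z\nabla_\infty=1/4$ and $\rho_\infty=7/16$, so the right side of \eqref{skein} is $(2n+1)/16$. The knot $J_0$ is trivial, and $J_{-1}$ is the amphichiral knot $6_3$. Hence $\rho_{J_n}=n(n+1)(2n+1)/96$ at $z^2=-1/2$. For $n=-4$ this gives
$$\Delta=(2t-3+2t^{-1})^2,\qquad\rho=-7/8\ \text{ at the roots of }\Delta.$$
By Corollary \ref{roots}, $J_{-4}$ is not ribbon. It is a two-bridge knot, so its Alexander module is cyclic. The multiples of $2t-3+2t^{-1}$ then form a metabolizer for the Blanchfield pairing, and $J_{-4}$ is algebraically slice. That it is not ribbon also follows from Lisca's classification \cite{Li}. The example shows that Theorem \ref{main} is not a consequence of the Seifert form.

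\emph{Double twist knots.} If $1-4ab$ is not a square, the Alexander polynomial of $[a,b]$ is irreducible. At a root $\xi$ we have $(\xi\Delta')^2=ab(4ab-1)z^2$ and $\rho=(a+b)(4ab-1)z^2/6$. Therefore
$$c_\xi([a,b])=\frac16\Big(\frac1a+\frac1b\Big).$$
If moreover $a+b\neq0$, the sum of $m$ copies of $[a,b]$ has ribbon genus at least $m/6$. When $ab<0$ these knots have finite order in the algebraic concordance group, so Levine--Tristram signatures give no bound.

\begin{rem}
The proofs rely on Rudolph's presentation, which requires a surface without local maxima. We have not extended them to slice discs. If the slice-ribbon conjecture holds, then Theorem \ref{main} is a slice obstruction, $c_\xi$ takes the same value on concordant knots for which it is defined, and every knot with $c_\xi\neq0$ has infinite order in the concordance group. A counterexample to any of these three statements would give a slice knot that is not ribbon.
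\end{rem}

\end{document}
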